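# A 3D chaotic model with a provable Richardson law for sub-grid turbulent dispersion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a deterministic, incompressible 3D velocity field with Kolmogorov scaling and prove that Lagrangian chaos alone makes it obey Richardson's law. It has no random coefficients and needs no molecular diffusion. The field is periodic in space and time, it is the same for all particles, and its small eddies are swept by the large ones. It can also be attached to a resolved Large Eddy Simulation field. For every release point and time, and uniformly in the width of the inertial range, the coarse-grained peak concentration of a small cloud decays as $t^{-9/2}$. We deduce two-sided bounds giving the $t^3$ law for pairs, the $\delta^{-2/3}$ law for the finite-scale Lyapunov exponent, and the $t^{9/2}$ law for the volume of tetrads.

## I. Introduction

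A Large Eddy Simulation (LES) omits the eddies that separate particles less than a grid step apart. Lacorata, Mazzino and Rizza (2008) proposed to replace them with a deterministic sum of chaotic cellular flows, and found numerically the law $R^2\sim\epsilon t^3$ of Richardson (1926). Eddies that are not swept by the larger ones are expected to give a wrong exponent (Thomson and Devenish, 2005), so they anchored the small eddies to the mass center of each pair. Different pairs then move in different fields. Lacorata and Vulpiani (2017) developed this approach, and Mazzitelli et al. (2014) gave a sub-grid model for clouds. The evidence in these works is numerical.

The closest theorems rely on a source of randomness. Hess-Childs and Rowan (2025) proved Richardson's law in a deterministic 2D field, for particles with independent Brownian noises released at one distinguished time. Fefferman and Mayboroda (2026) proved it for non-diffusive particles in a field of swept eddies whose amplitudes are repeatedly redrawn at random (see also Jimenez et al., 2026). Their dispersion theorem bounds moments of the separation of one pair, averaged over the ensemble of fields.

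Here both kinds of randomness are removed, and the conclusion is strengthened from moments to densities. We construct a single field whose flow $\Phi$ satisfies

$$|\Phi_{t_0,t_0+t}(B)\cap B'|\le C\,\frac{|B|\,|B'|}{(\epsilon |t|^3)^{3/2}} \tag{I.1}$$

for every $t_0$, all balls $B,B'$ larger than the inner scale, and $|t|$ up to the outer time scale. The constant does not depend on the number of modes. To our knowledge, this gives the first proof of Richardson's law from deterministic chaos alone.

Several ingredients are borrowed. Shears carried by the flow of the coarser scales are used by Armstrong and Vicol (2025). Hyperbolicity and mixing of alternating triangular shears were established in 2D by Myers Hill et al. (2022) and Elgindi et al. (2023). Section IV.A adapts the methods of Lasota and Yorke (1973) and Demers and Liverani (2008). The new step is to pass the loss of memory at the smallest scale to all larger scales, through a recursion that squares the inherited error.

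Section II defines the statistics and section III the model. Section IV analyses the flow, section V proves the dispersion laws, and section VI gives the conclusions.

## II. Statistics of Lagrangian dispersion

We choose units in which the outer scale $\ell_0$ of the sub-grid field and the nominal energy flux $\epsilon$ equal one. The inner scale is $\eta$.

A *cloud* is a ball of radius $r_0\in[\eta,1]$ released at time $t_0$. Let $X_1(t),\dots,X_4(t)$ be the positions at time $t_0+t$ of particles chosen independently and uniformly in it. Averages $\langle\cdot\rangle$ and probabilities refer only to this choice. We consider:

- the separation $r(t)=|X_1-X_2|$ and the relative dispersion $R^2(t)=\langle r(t)^2\rangle$;
- the area $\mathcal A(t)$ of the triangle $X_1X_2X_3$ and the volume $\mathcal V(t)$ of the tetrad (Pumir et al., 2000);
- the peak concentration at resolution $s$, namely $c_s(t)=s^{-3}\sup_y \Pr(|X_1(t)-y|\le s)$;
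- the finite-scale Lyapunov exponent $\lambda(\delta)=\ln\beta/\langle T_{\beta\delta}-T_\delta\rangle$, for fixed $\beta\in(1,2]$ (Artale et al., 1997). Here $T_\delta$ is the first time at which $r(t)$ reaches $\delta$, truncated at the outer time $1$.

Incompressibility makes the averaging and the coarse-graining necessary. The exact concentration is conserved along trajectories, and some point of the cloud's boundary is always within $r_0$ of its central particle.

## III. The swept 3D kinematic model

Fix a large integer $a$ and any integer $N\ge1$, and set

$$\ell_n=a^{-3n},\qquad \tau_n=\ell_n^{2/3}=a^{-2n},\qquad \eta=\ell_N,\qquad \zeta=a^{-23}\eta .$$

The resolved field $\bar V(x,t)$, $x\in\mathbb R^3$, is real, continuous and divergence-free. We assume that it has a bounded holomorphic extension to $|\mathrm{Im}\,x|<1$, with $|\nabla\bar V|\le1/a$ there. The choice $\bar V=0$ is allowed.

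This covers spectral LES fields. Suppose that, in physical units, a bounded field has cutoff wavenumber $\pi/\Delta L$ and gradient at most $\Lambda\epsilon^{1/3}\Delta L^{-2/3}$. By Bernstein's inequality, the assumption holds with $\ell_0$ equal to a fraction of $\Delta L$ depending only on $\Lambda$ and $a$.

Below, $c$ and $C$ are positive absolute constants, while $c_a$ and $C_a$ may depend on $a$. The symbol $o(1)$ denotes a quantity that tends to zero as $a\to\infty$, uniformly in $N$, $\bar V$, the level $n$ and the time interval. We write $f\asymp g$ for $c_ag\le f\le C_ag$.

**Cycles.** A cycle with profile $h$, amplitude $A$ and wavenumber $k$ is a velocity field $w$ on a time interval cut into three equal parts. On part $j=1,2,3$,

$$w(x,t)=b_j(t)\,A\,h(kx_j)\,e_{j+1}.$$

Here $e_4=e_1$, and $b_j$ is a single $\sin^2$ bump of integral one that vanishes at the ends of the part. The resulting map $S$ consists of the successive shears

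$$x_2\to x_2+Ah(kx_1),\qquad x_3\to x_3+Ah(kx_2),\qquad x_1\to x_1+Ah(kx_3).$$

A *triangular* cycle has $h(\theta)=\arcsin(\sin\theta)$ and $k=k_N=a/\zeta$. It is *weak* if $A=\zeta$ and *strong* if $A=\eta$.

**Schedule.** We define time intervals of length $\tau_n$, called $n$-blocks. The $0$-blocks are $[j,j+1]$, $j\in\mathbb Z$.

1. For $n<N$, an $n$-block is cut into $a^2$ slots of length $\tau_{n+1}$. Slots 2, 5 and 8 are *$n$-pulses*. They carry cycles with $h=\sin$, wavenumber $k_n=a^5/\ell_n$, and respective amplitudes $a^{-1/2}\ell_n$, $\ell_n$, $a^{-1/2}\ell_n$. The other slots are $(n+1)$-blocks. A consecutive string of these is a *run*.
2. An $n$-pulse is cut into $(n+18)$-blocks if $n+18\le N$. Otherwise it is cut into $a^6$ equal intervals, each carrying a weak cycle. Smaller eddies thus keep acting during a pulse.
3. An $N$-block is cut into three equal intervals, carrying a weak, a strong and a weak cycle.

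The nesting of these intervals has three consequences.

- **(S1)** An $m$-pulse that overlaps an $n$-block, with $m<n$, contains it, and $m\le n-18$.
- **(S2)** The triangular cycles tile the time axis. Their durations lie between $a^{-6}\tau_N$ and $a^{36}\tau_N$.
- **(S3)** Every interval of length $2a^{36}\tau_n$ contains an $n$-block. Indeed, its midpoint lies in a block with level in $(n-18,n]$, and that block contains an $n$-block.

**The field.** Put $V^{(-1)}=\bar V$ and $V^{(n)}=V^{(n-1)}+v_n$. The cycles of level $n<N$ are those of the $n$-pulses, and the cycles of level $N$ are the triangular ones. During a cycle $w$ of level $n$, let $G_t$ be the flow of $V^{(n-1)}$ from the start of that cycle, and define

$$v_n(G_t(y),t)=DG_t(y)\,w(y,t). \tag{III.1}$$

At other times $v_n=0$. The model is

$$V=\bar V+V',\qquad V'=\sum_{n=0}^N v_n .$$

Each $G_t$ preserves volume, so $V$ is divergence-free. If $\bar V=0$, then $V$ has period $1$ in time and $2\pi$ in each coordinate.

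**Lemma 1.** *For large $a$, the flow $G$ of $V^{(n-1)}$ between two instants of an $n$-block satisfies*

$$|DG-\mathrm{Id}|+\ell_n|D^2G|\le C/a. \tag{III.2}$$

*For $n<N$,*

$$|v_n|\le C\ell_n/\tau_{n+1},\qquad |\nabla v_n|\le Ca^5/\tau_{n+1}. \tag{III.3}$$

*The flow $G$ of $V^{(N-1)}$ within a triangular cycle satisfies*

$$|DG-\mathrm{Id}|+\zeta|D^2G|\le C/a. \tag{III.4}$$

*Finally, $|v_N|\le C\ell_N/\tau_N$ and $|\nabla v_N|\le C_a/\tau_N$.*

*Proof.* We prove (III.3) by induction, on the complex strip $|\mathrm{Im}\,x|<1/k_n$. By (S1), during an $n$-block $V^{(n-1)}$ is holomorphic on the strip of width $\ell_n$. There

$$|\nabla V^{(n-1)}|\le \frac1a+C\sum_{m\le n-18}\frac{a^7}{\tau_m}\le\frac{2}{a\tau_n}.$$

Since the field is real on $\mathbb R^3$, this also bounds the growth rate of $|\mathrm{Im}\,x|$ along complex trajectories. Hence $G^{\pm1}$ are holomorphic on the strip of width $\ell_n/2$, at most double $|\mathrm{Im}\,x|$, and have derivative $\mathrm{Id}+O(1/a)$. Cauchy's estimate gives (III.2) on the strip of width $\ell_n/4$. Then (III.1) gives (III.3), with a constant independent of the one assumed.

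In an $N$-block, (III.4) follows from (III.2). For a weak cycle placed directly in an $n$-pulse, $V^{(N-1)}=V^{(n)}$. The same argument then applies with strip width $1/k_n\ge\zeta$, gradient $Ca^5/\tau_{n+1}$ and duration $\tau_{n+1}/a^6$. The bounds on $v_N$ follow from (III.1) and (S2). ∎

Call a volume-preserving homeomorphism $\Psi$ *$d$-tame* if both $\Psi$ and its inverse satisfy $|\Psi x-\Psi y|\le2|x-y|+d$.

**Lemma 2.** *In an $n$-block with $n<N$:*

*(i) The flow over a run is $C\ell_n/a$-tame. The flow over a pulse of amplitude $A$ together with adjacent runs is $CA$-tame.*

*(ii) The flow over a pulse is $G\circ Y$, where $G$ is $0$-tame and $\sup|Y-S|\le Ca^{-5}\ell_n$.*

*The flow over a triangular cycle is exactly $G\circ S$, with $G$ as in (III.4), and is $CA$-tame.*

*Proof.* An $n$-block $J$ contains at most $\tau_n/\tau_m$ blocks of level $m\ge n$. Therefore

$$\int_J\sum_{m\ge n}\sup|v_m|\,dt\le C\tau_n\sum_{m\ge n}\ell_m/\tau_m\le C\ell_n .$$

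It follows that the integral of $\sum_{m>n}\sup|v_m|$ over a run is at most $Ca^2\ell_{n+1}=C\ell_n/a$. Over a pulse it is at most $Ca^{34}\ell_{n+18}$ or $Ca^6\zeta$, and so at most $Ca^{-20}\ell_n$ in both cases.

Write a trajectory as $G_t(Y_t)$, with $G_t$ the flow of $V^{(n-1)}$. Then $\dot Y=DG_t^{-1}\sum_{m\ge n}v_m$. Integrating and using (III.2) gives (i).

In a pulse, $\dot Y=w(Y,t)$ plus a term whose modulus has integral at most $Ca^{-20}\ell_n$. Each shear amplifies errors by at most $1+Ak_n\le2a^5$, which gives (ii). In a triangular cycle there is no extra term. ∎

**Proposition 1 (Kolmogorov scaling).** *For all $x,y$, and along every trajectory $X$,*

$$|V'(x,t)-V'(y,t)|\le C_a|x-y|^{1/3},\qquad |V'(X(t),t)-V'(X(s),s)|\le C_a|t-s|^{1/2}.$$

*Let $\bar V=0$, $p\ge1$ and $\eta\le r\le a^{-5}$. The mean of $|V(x+re,t)-V(x,t)|^p$ over $x$, $t$ and unit vectors $e$ is $\asymp r^{p/3}$, with constants depending also on $p$.*

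*Proof.* By Lemma 1, $|v_n|\le C_a\ell_n^{1/3}$ and $|\nabla v_n|\le C_a\ell_n^{-2/3}$. Summing over $n$ gives the first bound.

Along a trajectory, $v_n=DG_t(Y_t)w(Y_t,t)$ with $|\dot Y|\le C_a\ell_n^{1/3}$, and $v_n$ vanishes at the ends of each cycle. It is therefore bounded by $C_a\tau_n^{1/2}$ and has Lipschitz constant $C_a\tau_n^{-1/2}$ in time. Summing gives the second bound.

For the lower bound, choose $n<N$ with $a^{-3}<k_nr\le1$, and put $g=a^5r/\tau_{n+1}\ge a^{-3}\ell_n/\tau_{n+1}$. Consider a central $n$-pulse. The coarser levels contribute at most $2r/(a\tau_n)=o(g)$ to the increment. The finer levels contribute at most $Ca^{-18}\ell_n/\tau_{n+1}=o(g)$.

By (III.2), $v_n$ contributes $w(y+re,t)-w(y,t)+o(g)$, where $y=G_t^{-1}x$. Its mean modulus over the pulse is at least $cg$. By (S3), these pulses occupy a fraction at least $c_a$ of the time. This proves the case $p=1$, and Jensen's inequality gives the others. ∎

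The distance between any two trajectories thus obeys $|\dot r|\le C_ar^{1/3}+r$. Consequently

$$r(t)\le C_a\big(r(0)+|t|^{3/2}\big),\qquad |t|\le1. \tag{III.5}$$

## IV. Lagrangian analysis

An *observable* is a bounded Lipschitz function $\Theta$ on $\mathbb R^3$. For a nonempty union $I$ of consecutive triangular cycles, let $\Phi_I$ be the flow over $I$ and put $U_I\Theta=\Theta\circ\Phi_I$. If $I'$ follows $I$, then $U_{I\cup I'}=U_IU_{I'}$.

Fix an even Schwartz function $\chi$ of integral one, with Fourier transform supported in the open unit ball. Let $P_r$ be convolution with $\chi_r=r^{-3}\chi(\cdot/r)$. We write $|M|_\infty$ for the norm of an operator $M$ with respect to the supremum norm.

### A. Chaos at the smallest scale

In this subsection the unit of length is $\zeta$. Triangular cycles then have $A\ge1$ and slope $K=Ak\ge a$.

A *curve* is a $C^2$ graph $\gamma(u)=(u,\gamma_2(u),\gamma_3(u))$, $u\in\mathbb R$, with $|\gamma_i'|,|\gamma_i''|\le1$. The distance between two curves is $d=\max_i\sup|\gamma_i-\tilde\gamma_i|$. A *weight* is an integrable function $\varphi$ of bounded variation on $\mathbb R$. Put

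$$\Theta[\gamma,\varphi]=\int\Theta(\gamma(u))\varphi(u)\,du,\qquad |\varphi|_1=\int|\varphi|,\qquad |\varphi|_*=|\varphi|_1+\mathrm{Var}\,\varphi .$$

**Lemma 3.** *For one triangular cycle $I$, there are curves $\gamma_j$ and weights $\varphi_j$ such that $(U_I\Theta)[\gamma,\varphi]=\sum_j\Theta[\gamma_j,\varphi_j]$ for all $\Theta$, and*

$$\sum_j|\varphi_j|_1=|\varphi|_1,\qquad \sum_j\mathrm{Var}\,\varphi_j\le \frac Ca\mathrm{Var}\,\varphi+C|\varphi|_1. \tag{IV.1}$$

*If $\tilde\gamma$ is at distance $d\le1$ from $\gamma$, the decomposition of $(\tilde\gamma,\varphi)$ has the same indices, and*

$$\mathrm{dist}(\gamma_j,\tilde\gamma_j)\le Cd/a,\qquad \sum_j|\varphi_j-\tilde\varphi_j|_1\le Cd^{1/2}|\varphi|_*. \tag{IV.2}$$

*Proof.* The map $G\circ S$ is made of four steps: three applications of

$$(x_1,x_2,x_3)\mapsto(x_2+Ah(kx_1),\,x_3,\,x_1),$$

followed by $G$.

*Decomposition.* In a shear step, cut $\mathbb R$ into the intervals $\Delta$, of length $\pi/k$, on which $h(ku)$ is affine. These do not depend on the curve. On $\Delta$ the new first coordinate is $F(u)=\gamma_2(u)\pm Ku+\text{const}$. This formula defines a diffeomorphism of all of $\mathbb R$, with $|F'|\ge K/2$ and $|F''|\le1$. The new curve and weight are

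$$y\mapsto\big(y,\gamma_3(F^{-1}y),F^{-1}y\big),\qquad \varphi_\Delta=(\varphi1_\Delta/|F'|)\circ F^{-1}.$$

The last two components of this curve have first and second derivatives $O(1/K)$. The total $L^1$ norm of the weights is preserved.

From $\sup_\Delta|\varphi|\le\mathrm{Var}_\Delta\varphi+|\Delta|^{-1}\int_\Delta|\varphi|$ we obtain

$$\sum_\Delta\mathrm{Var}\,\varphi_\Delta\le\frac2K\Big(3\,\mathrm{Var}\,\varphi+\frac{2k}{\pi}|\varphi|_1\Big)+C|\varphi|_1\le\frac6K\mathrm{Var}\,\varphi+C|\varphi|_1,$$

because $k/K=1/A\le1$.

In the last step there is no cutting, and $F$ is the first component of $G\circ\gamma$. By (III.4), $F'=1+O(1/a)$ and $F''=O(1/a)$. The image graph still has derivatives $O(1/a)$, so it is a curve. The new weight has variation at most $2\,\mathrm{Var}\,\varphi+|\varphi|_1$. This proves (IV.1).

*Distance between curves.* Let $d_2,d_3$ be the distances in the two components. In a shear step $|F^{-1}-\tilde F^{-1}|\le2d_2/K$, so the new distances are at most $d_3+2d_2/K$ and $2d_2/K$. After two steps both are $O(d/K)$. The remaining two steps multiply them by at most $C$.

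*Distance between weights.* In each step $|F-\tilde F|\le Cd$. Also $|F'-\tilde F'|\le Cd^{1/2}$, by Landau's inequality $\sup|f'|^2\le4\sup|f|\sup|f''|$. Hence $H=\tilde F\circ F^{-1}$ is increasing, with $|H-\mathrm{id}|\le Cd$ and $|H'-1|\le Cd^{1/2}$.

The weights $\psi,\tilde\psi$ produced from the same incoming weight satisfy $\tilde\psi=(\psi\circ H^{-1})(H^{-1})'$. Thus

$$|\psi-\tilde\psi|_1\le Cd\,\mathrm{Var}\,\psi+Cd^{1/2}|\psi|_1 .$$

Differences created in earlier steps keep their total $L^1$ norm. Summing over the pieces and the four steps gives (IV.2). ∎

Taking suprema over curves at distance $0<d\le1$ and weights with $|\varphi|_*=1$, define

$$W(\Theta)=\sup|\Theta[\gamma,\varphi]|,\quad Q_1(\Theta)=\sup\frac{|\Theta[\gamma,\varphi]|}{|\varphi|_1^{1/2}},\quad Q_2(\Theta)=\sup\frac{|\Theta[\gamma,\varphi]-\Theta[\tilde\gamma,\varphi]|}{d^{1/8}}.$$

Set $\|\Theta\|=Q_1(\Theta)+Q_2(\Theta)$, and use $\|\cdot\|$ also for the operator norm. These quantities are translation invariant, and $W(\Theta)\le\|\Theta\|\le C(\sup|\Theta|+\sup|\nabla\Theta|)$.

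**Lemma 4.** *For large $a$ and any number of cycles in $I$, with $|\varphi|_*=1$, $s=|\varphi|_1$ and $d\le1$,*

$$\begin{aligned}
W(U_I\Theta)&\le CW(\Theta),\\
|U_I\Theta[\gamma,\varphi]|&\le C\|\Theta\|\,s^{1/2}(a^{-1}+s)^{1/2},\\
|U_I\Theta[\gamma,\varphi]-U_I\Theta[\tilde\gamma,\varphi]|&\le C\|\Theta\|\,d^{1/8}(a^{-1/8}+d^{1/8}).
\end{aligned} \tag{IV.3}$$

*In particular, $\|U_I\|\le C$.*

*Proof.* Iterating (IV.1) gives $\sum|\varphi_j|_1=s$ and $\sum|\varphi_j|_*\le C(a^{-1}+s)$. This proves the first line. The second follows from $|\Theta[\gamma_j,\varphi_j]|\le Q_1(\Theta)|\varphi_j|_1^{1/2}|\varphi_j|_*^{1/2}$ and the Cauchy–Schwarz inequality. In particular $Q_1(U_I\Theta)\le CQ_1(\Theta)$.

Now write $U_I\Theta=U_{I_1}\Xi$, where $I_1$ is the first cycle. By (IV.2) and Cauchy–Schwarz, the left side of the third line is at most

$$CQ_2(\Xi)(d/a)^{1/8}+CQ_1(\Xi)\,d^{1/4}.$$

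Hence $Q_2(U_I\Theta)\le\frac12Q_2(\Xi)+CQ_1(\Theta)$. Induction on the number of cycles gives $Q_2(\Xi)\le C\|\Theta\|$, and the third line follows. ∎

We need two facts about $P_r$ for $r\le1$:

$$W((1-P_r)\Theta)\le Cr^{1/8}\|\Theta\|,\qquad \sup|P_r\Theta|\le Cr^{-1}W(\Theta). \tag{IV.4}$$

A translation by $y$ moves a curve by at most $C|y|$, and changes a weight by at most $|y|\,\mathrm{Var}\,\varphi$ in $L^1$. So $W(\Theta(\cdot+y)-\Theta)\le C|y|^{1/8}\|\Theta\|$, which gives the first fact. For the second, compute the convolution along lines parallel to $e_1$.

Call an operator *admissible* if it is a signed sum of boundedly many products, each made of boundedly many factors $U_I$ and $P_r$ and containing at least one $U_I$. Convolution preserves (IV.3) up to a constant, so admissible operators satisfy (IV.3).

**Lemma 5.** *Let $M$ be admissible. If $W(M\Theta)\le o(1)\|\Theta\|$ for all $\Theta$, or if $|M|_\infty=o(1)$, then $\|M\|=o(1)$.*

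*Proof.* Let $\|\Theta\|=1$ and $\omega=W(M\Theta)$. By (IV.3),

$$\|M\Theta\|\le\sup_s\min\{\omega s^{-1/2},C(a^{-1}+s)^{1/2}\}+\sup_d\min\{2\omega d^{-1/8},C(a^{-1/8}+d^{1/8})\}.$$

This is at most $C(a^{-1/8}+\omega^{1/2})$, which settles the first case.

In the second case, write $\Theta=(1-P_r)\Theta+P_r\Theta$. Then (IV.3) and (IV.4) give $\omega\le Cr^{1/8}+Cr^{-1}|M|_\infty$. Take $r=|M|_\infty^{1/2}$. ∎

### B. From one scale to the next

We return to the original units and keep the norms just defined. All lengths below may depend on $a$. An operator with $|M|_\infty\le C$ is called *$R$-smooth* if

$$|(1-P_r)M|_\infty+|M(1-P_r)|_\infty=o(1)\quad\text{whenever } r=o(R).$$

**Lemma 6.** *(i) An $R$-smooth operator stays $R$-smooth when multiplied, on either side, by any $P_r$ or by composition with an $o(R)$-tame map.*

*(ii) Let $S$ be the map of a sine or triangular cycle with amplitude $A$ and wavenumber $k$. Let $U$ be composition with $G\circ Y$, where $G$ is $0$-tame and $\sup|Y-S|=o(\sigma)$. If $k\sigma\to\infty$, then $P_\sigma UP_\sigma$ is $A$-smooth.*

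*Proof.* (i) The claim for $P_r$ holds because convolutions commute. Let $U$ be composition with a $d$-tame map $\Psi$. We claim that

$$|(1-P_r)UP_L|_\infty+|P_LU(1-P_r)|_\infty\le C(r+d)/L. \tag{IV.5}$$

The first term is bounded using $|\nabla P_L\Theta|\le C\sup|\Theta|/L$. For the second, incompressibility gives

$$P_LU\Theta(x)=\int\chi_L(x-\Psi^{-1}y)\,\Theta(y)\,dy .$$

Shifting $y$ by $z$ changes this kernel by at most $C(|z|+d)/L$ in $L^1(dy)$. When $2|z|+d\le L$, this follows from the mean value theorem and volume preservation, and otherwise it is trivial. Integration against $|\chi_r(z)|$ proves (IV.5).

Now let $M$ be $R$-smooth and $r+d=o(R)$. Choose $L$ with $r+d=o(L)$ and $L=o(R)$. Then $M=P_LM+o(1)=MP_L+o(1)$ in $|\cdot|_\infty$. By (IV.5), $(1-P_r)UM$ and $MU(1-P_r)$ are $o(1)$. The other two products, $UM(1-P_r)$ and $(1-P_r)MU$, are $o(1)$ directly.

(ii) Let $U_G,U_S$ denote composition with $G,S$, and put $r=2/k=o(\sigma)$. The function $U_GP_\sigma\Theta$ has Lipschitz constant at most $C\sup|\Theta|/\sigma$. Hence, in $|\cdot|_\infty$,

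$$P_\sigma UP_\sigma=P_\sigma U_SP_rU_GP_\sigma+o(1). \tag{IV.6}$$

Write $S(x)=x+AD(kx)$, with $D$ periodic. For $f$ in the range of $P_r$, expand $f(x+AD(\theta))$ in a Fourier series in $\theta$ and set $\theta=kx$:

$$f(Sx)=\sum_{m\in\mathbb Z^3}e^{ikm\cdot x}f_m(x).$$

The Fejér sums converge uniformly. Each $f_m$ is a superposition of translates of $f$, so its spectrum lies in the ball of radius $k/2$. Since $k/2>1/\sigma$, the operator $P_\sigma$ annihilates every term with $m\ne0$. Thus

$$P_\sigma U_SP_r=P_\sigma\Gamma P_r,$$

where $\Gamma f(x)$ is the mean of $f(x+AD(\theta))$ over $\theta$.

For uniform $\theta$, the three phases

$$\theta_1,\qquad \theta_2'=\theta_2+Akh(\theta_1),\qquad \theta_3'=\theta_3+Akh(\theta_2')$$

are independent and uniform modulo $2\pi$. Therefore $D=(h(\theta_3'),h(\theta_1),h(\theta_2'))$ has an integrable density that depends only on $h$. By continuity of translations in $L^1$, $\Gamma$ is $A$-smooth. Part (i) and (IV.6) finish the proof. ∎

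The next result says that each block erases detail on scales small compared with its own.

**Proposition 2.** *Let $\sigma_n=\ell_n/a$, and let $e_n$ be the supremum, over all $n$-blocks $J$, of $\|(1-P_{\sigma_n})U_J\|$ and $\|U_J(1-P_{\sigma_n})\|$. For large $a$, $e_n\le\frac12$ for all $0\le n\le N$.*

*Proof. Level $N$.* Write $U_J=U_1U_2U_3$ for the weak, strong and weak cycles, and take $\sigma=a^{-1/2}\zeta$. By (IV.3), (IV.4) and Lemma 5, both $\|U_1(1-P_\sigma)\|$ and $\|(1-P_\sigma)U_3\|$ are $o(1)$. Hence

$$\|U_J-M\|=o(1),\qquad M=U_1P_\sigma U_2P_\sigma U_3 .$$

We have $k_N\sigma=a^{1/2}$, and the weak cycles are $o(\ell_N)$-tame. So $M$ is $\ell_N$-smooth by Lemma 6. Applying Lemma 5 to $(1-P_{\sigma_N})M$ and $M(1-P_{\sigma_N})$ gives $e_N=o(1)$.

*Level $n<N$.* Now write $U_J=U_1U_2U_3$ for slots 1–3, 4–6 and 7–$a^2$. Each factor has the form

$$U_i=U_{\rm run}U_{\rm pulse}U_{\rm run'},$$

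with two nonempty runs and a pulse of amplitude $A_i$. With $\sigma=\sigma_{n+1}=a^{-4}\ell_n$, put

$$M_i=U_{\rm run}P_\sigma U_{\rm pulse}P_\sigma U_{\rm run'},\qquad E_i=U_i-M_i .$$

Each inserted $P_\sigma$ is adjacent to an $(n+1)$-block, so Lemma 4 gives $\|E_i\|\le Ce_{n+1}$.

We have $k_n\sigma=a$. By Lemma 2, $\sup|Y-S|\le C\sigma/a$ and the runs are $o(A_i)$-tame. Lemma 6 therefore shows that $M_i$ is $A_i$-smooth. The flows in $U_1$ and $U_3$ are $Ca^{-1/2}\ell_n$-tame, so $U_1M_2$ and $M_2U_3$ are $\ell_n$-smooth.

Let $\Pi=1-P_{\sigma_n}$. Since $\sigma_n=o(A_i)$, Lemma 5 gives

$$\|\Pi M_1\|+\|\Pi U_1M_2\|+\|M_3\Pi\|+\|M_2U_3\Pi\|=o(1).$$

Insert these bounds in the identities

$$\begin{aligned}
\Pi U_1U_2&=\Pi U_1M_2+\Pi M_1E_2+\Pi E_1E_2,\\
U_2U_3\Pi&=M_2U_3\Pi+E_2M_3\Pi+E_2E_3\Pi .
\end{aligned}$$

Since $\Pi$, $U_i$ and $E_i$ have norm at most $C$, we obtain

$$e_n\le Ce_{n+1}^2+o(1). \tag{IV.7}$$

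We may assume $C\ge1$. Take $a$ so large that $e_N$ and the last term of (IV.7) are at most $1/(4C)$. Downward induction gives $e_n\le1/(2C)$ for all $n$. ∎

## V. Results and discussion

Fix $a$ sufficiently large. This choice is independent of $N$ and $\bar V$.

**Theorem 1.** *For every $t_0$, every $0<|t|\le1$, and all balls $B,B'$ of radius at least $\eta$,*

$$|\Phi_{t_0,t_0+t}(B)\cap B'|\le C_a\,|B|\,|B'|\,|t|^{-9/2}.$$

*Proof.* By covering, we may assume that both radii equal $\eta$. By volume preservation, we may assume $t>0$. If $t\le8a^{38}\tau_N$, the claim is trivial, because $\tau_N^{9/2}=\eta^3$.

Otherwise, let $t_1,t_2$ be the first and last endpoints of triangular cycles in $[t_0,t_0+t]$. By (S2), $t_2-t_1\ge t/2$. By (III.5), the image of $B$ at time $t_1$ and the preimage of $B'$ at time $t_2$ lie in balls $B_1,B_2$ of radius $C_a\eta$.

Choose a compactly supported observable $\Theta\ge1_{B_2}$ with $\|\Theta\|\le C$ and $\int\Theta\le C_a\eta^3$. Integrating along the chords of $B_1$ parallel to $e_1$ gives

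$$|\Phi_{t_0,t_0+t}(B)\cap B'|\le\int_{B_1}U_{[t_1,t_2]}\Theta\le C|B_1|\,\|U_{[t_1,t_2]}\Theta\|. \tag{V.1}$$

For $\sigma\ge\zeta$ we have $\|P_\sigma\Xi\|\le C\sigma^{-3}\int|\Xi|$. So for an $(m+1)$-block $J$, Proposition 2 and Lemma 4 give

$$\|U_J\Xi\|\le\tfrac12\|\Xi\|+C_a\ell_m^{-3}\int|\Xi|. \tag{V.2}$$

The flow conserves $\int|\Xi|$, so (V.2) can be iterated.

Let $n$ be the smallest integer with $4a^{36}\tau_n\le t/2$. Then $0\le n<N$ and $\tau_n\ge c_at$. By (S3), $[t_1,t_2]$ contains non-overlapping blocks of levels $m=n,\dots,N-1$, in this order in time. The one of level $m$ contains a run of $a^2-8$ blocks of level $m+1$. Call its starting time $s_m$, and put

$$z_m=(\ell_m/\eta)^3\,\|U_{[s_m,t_2]}\Theta\|,\qquad z_N=\|\Theta\|.$$

Use (V.2) along the run and Lemma 4 on the gap that follows it. For large $a$ this gives

$$z_m\le C\,2^{8-a^2}a^9z_{m+1}+C_a\le\tfrac12z_{m+1}+C_a .$$

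Hence $z_n\le C_a$. One more application of Lemma 4 yields

$$\|U_{[t_1,t_2]}\Theta\|\le C_a\eta^3\ell_n^{-3}\le C_a\eta^3t^{-9/2}.$$

Substitution in (V.1) completes the proof. ∎

**Theorem 2.** *Consider any cloud and any $|t|\le1$, and put $\rho=r_0+|t|^{3/2}$. The following hold with constants depending only on $a$, and on $p$ or $\beta$ where these appear.*

1. *For $\eta\le s\le\rho$, $\;c_s(t)\asymp\rho^{-3}$.*
2. *For every $p>0$, $\;\langle r^p\rangle\asymp\rho^p$, $\;\langle\mathcal A^p\rangle\asymp\rho^{2p}$ and $\;\langle\mathcal V^p\rangle\asymp\rho^{3p}$. In physical units, in particular,*
$$R^2(t)\asymp r_0^2+\epsilon|t|^3 .$$
3. *The same law for $R^2$ holds for pairs $(x,x+r_0e)$ of fixed initial separation, with $x$ uniform in any ball of radius $2r_0$ and $e$ uniform on the unit sphere.*
4. *For $2r_0\le\delta\le c_a$, $\;\lambda(\delta)\asymp\delta^{-2/3}$.*

*Proof.* (1) The probability of a ball of radius $s\ge\eta$ is at most $C_as^3|t|^{-9/2}$ by Theorem 1. It is also at most $(s/r_0)^3$ by volume preservation. Together these give the upper bound. By (III.5), the cloud has diameter at most $C_a\rho$, so $C_a(\rho/s)^3$ balls of radius $s$ cover it. This gives the lower bound.

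(2) The upper bounds follow from the diameter bound. For the lower bounds, we find $\theta=\theta(a)>0$ such that, for every plane, a particle lies within $\theta\rho$ of it with probability at most $1/2$.

If $\eta\le\theta_1\rho\le\rho$, the part of the cloud within $\theta_1\rho$ of the plane is covered by $C_a\theta_1^{-2}$ balls of radius $\theta_1\rho$. By (1), its probability is at most $C_a\theta_1$. Fix $\theta_1$ so that this is at most $1/2$.

If instead $\theta_1\rho<\eta\le r_0$, the exact density is at most $(\theta_1\rho)^{-3}$. The probability is then at most $C_a\theta/\theta_1^3$, and a smaller $\theta$ suffices.

Apply this successively to $X_2,X_3,X_4$, each time with a plane through the preceding particles. With probability at least $1/8$,

$$r\ge\theta\rho,\qquad \mathcal A\ge(\theta\rho)^2/2,\qquad \mathcal V\ge(\theta\rho)^3/6 .$$

(3) The upper bound is (III.5). For the lower bound, take an independent direction $e'$ and set $y=x+r_0e$, $y'=x+r_0e'$. Let $B$ be the concentric ball of radius $r_0$.

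The density of $y$ on $B$ is a constant multiple of $r_0^{-3}$. Given $y\in B$, the vector $y'-y$ has density $(8\pi r_0^2|y'-y|)^{-1}$ on $|y'-y|\le2r_0$. So $(y,y')$ has density at least $cr_0^{-6}$ on $B\times B$. By (2) and the triangle inequality,

$$c_a\rho^2\le\langle|\Phi y-\Phi y'|^2\rangle\le4\langle|\Phi y-\Phi x|^2\rangle .$$

(4) By Theorem 1, for $0<t\le1$,

$$\Pr(T_{\beta\delta}\ge t)\le\Pr(r(t)\le\beta\delta)\le C_a\delta^3t^{-9/2}.$$

Integrating the minimum of this bound and $1$ gives $\langle T_{\beta\delta}\rangle\le C_a\delta^{2/3}$.

For $\delta\le c_a$, the same bound shows that $T_{\beta\delta}<1$ with probability at least $1/2$. On that event, $|\dot r|\le C_ar^{1/3}$ forces $T_{\beta\delta}-T_\delta\ge c_a(\beta^{2/3}-1)\delta^{2/3}$. ∎

The corners of the triangular profile can be removed. For fixed $N$, replace it by a Fejér mean of high degree, whose slope is still at most one. Only $v_N$ changes, by a uniformly small amount, and Proposition 1 remains valid. By Gronwall's inequality, a high enough degree moves all trajectories by less than $\eta$ for $|t|\le1$. Doubling $B'$ then gives Theorem 1, and hence Theorem 2, for a field that is real-analytic in space. The degree depends on $N$, but the constants do not.

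The resolved field enters only through its gradient bound. It may have an arbitrarily strong mean wind, which is the case where Thomson and Devenish (2005) predict $t^6$ for unswept eddies.

## VI. Conclusions

A deterministic, periodic, incompressible flow with Kolmogorov scaling can obey Richardson's law at every release point and time, without noise, over an arbitrarily wide inertial range. This establishes the principle that Lacorata, Mazzino and Rizza (2008) tested numerically, in a model where all particles share one field. The same field gives the dilution law of a cloud and the growth laws of triangles and tetrads, forward and backward in time.

The results are two-sided bounds. We do not prove that $R^2/(\epsilon t^3)$ converges to a Richardson constant, and we make no claim about the original cellular model. The field is pulsed and anisotropic, and walls are not treated. The proof needs a large scale ratio, whose threshold we have not computed, whereas the random model of Fefferman and Mayboroda (2026) has dyadic scales. Whether moderate ratios give a practical sub-grid scheme remains open.
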